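\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=green]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\kk}{\Bbbk}
\newcommand{\kb}{\overline{\Bbbk}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\LC}{\operatorname{LC}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Proj}{\operatorname{Proj}}
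\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\reg}{\mathrm{reg}}

\begin{document}

\title[Int-amplified endomorphisms with arbitrary singularities]
{Building blocks of int-amplified endomorphisms without assumptions on the singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a normal projective variety with an int-amplified endomorphism. We do not assume that $K_X$ is $\Q$-Cartier. We construct a birational model of klt type over $X$ to which every surjective endomorphism of $X$ lifts. Up to a quasi-\'etale cover, this model is of Fano type over an abelian variety. Hence the equivariant minimal model program applies to every such $X$, and $X$ is of Calabi--Yau type.
\end{abstract}

\subjclass[2020]{14E30, 32H50, 14B05}
\keywords{int-amplified endomorphism, equivariant MMP, klt model, Albanese map, Fano type, Calabi--Yau type}

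\maketitle
\tableofcontents

\section{Introduction}
The ground field is $\C$.

A surjective endomorphism $f$ of a projective variety $X$ is {\it int-amplified} if $f^*H-H$ is ample for some ample divisor $H$. Polarized endomorphisms, for which $f^*H\sim qH$ with $q>1$, are the basic examples. We say that $X$ is {\it of klt type} if $(X,\Theta)$ is klt for some $\Q$-divisor $\Theta\ge0$, and {\it of Fano type} over a base if moreover $-(K_X+\Theta)$ can be taken ample over that base.

Extending the polarized case \cite{MZ}, Meng \cite[Theorem 1.10]{Me} showed that an equivariant minimal model program (MMP) reduces an int-amplified endomorphism to one of a $Q$-abelian variety, that is, a quasi-\'etale quotient of an abelian variety. His theorem assumes that $X$ is $\Q$-factorial and klt. One cannot achieve this by resolving the singularities, because a non-invertible endomorphism rarely lifts to a resolution. Our first result removes the assumption. The modification $X'\to X$ in it is unavoidable; see Example \ref{exa-join}.

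\begin{theorem}\label{main-mmp}
Let $f$ be an int-amplified endomorphism of a normal projective variety $X$. Then there is a birational morphism $X'\to X$ from a $\Q$-factorial klt projective variety with the following properties.
\begin{itemize}
\item[(1)] There is an $s>0$ such that $h^s$ lifts to $X'$ for every surjective endomorphism $h$ of $X$.
\item[(2)] After $f$ is replaced by a power, there is an $f$-equivariant sequence
$$X\longleftarrow X'=X_1\dashrightarrow X_2\dashrightarrow\cdots\dashrightarrow X_r=Y$$
in which $Y$ is $Q$-abelian and each $X_i\dashrightarrow X_{i+1}$ is a divisorial contraction, a flip or a Fano contraction over $Y$.
\end{itemize}
\end{theorem}

For $\Q$-factorial klt $X$, Yoshikawa \cite[Theorem 1.3]{Yo21} refined Meng's theorem: some quasi-\'etale cover of $X$ is of Fano type over its Albanese variety. In general the Albanese map of such a cover is not a morphism. The next theorem says that this is the only new phenomenon, and that it accounts for all the singularities of $X$ which are not of klt type.

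\begin{theorem}\label{main-str}
Let $X$ be a normal projective variety admitting an int-amplified endomorphism. Then there is a quasi-\'etale Galois cover $\widetilde X\to X$, with group $G$, for which the following hold. Here $\Gamma$ is the normalized graph of the Albanese map $\widetilde X\dashrightarrow A$, and $X^\flat:=\Gamma/G$.
\begin{itemize}
\item[(1)] $\Gamma\to A$ is surjective and equi-dimensional with connected fibres, and $\Gamma$ is of Fano type over $A$. The cover $\Gamma\to X^\flat$ is quasi-\'etale.
\item[(2)] $X^\flat$ is of klt type. The morphism $X^\flat\to X$ is an isomorphism exactly over the open set where $X$ is locally of klt type.
\item[(3)] Every surjective endomorphism of $X$ lifts to $X^\flat$ and descends to $A/G$, without iteration.
\end{itemize}
\end{theorem}

By \cite[Theorems 1.5 and 1.6]{Me}, $-K_X$ is weakly numerically equivalent to an effective divisor, and $X$ is lc if it is $\Q$-Gorenstein. Broustet and Gongyo \cite[Conjecture 1.2]{BG} conjectured that every normal projective variety with a polarized endomorphism is of Calabi--Yau type. Yoshikawa \cite[Corollary 1.3]{Yo26} recently proved this, for int-amplified endomorphisms, when $X$ is $\Q$-Gorenstein or of klt type. Together with his result, Theorem \ref{main-mmp} gives the general case.

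\begin{theorem}\label{main-cy}
Let $X$ be a normal projective variety admitting an int-amplified endomorphism. Then there is a $\Q$-divisor $\Theta\ge 0$ such that $(X,\Theta)$ is lc and $K_X+\Theta\sim_\Q0$.
\end{theorem}

The last theorem extends \cite[Theorem 1.11]{Me} and \cite[Corollary 1.4]{Yo21}, which treat smooth rationally connected varieties.

\begin{theorem}\label{main-fano}
Let $f$ be an int-amplified endomorphism of a normal projective variety $X$. Then $X$ is of Fano type if and only if $\pi_1(X_{\reg})$ is finite. In this case some power of $f^*$ is diagonalizable on $\Cl(X)_\Q$, and its eigenvalues are integers greater than $1$.
\end{theorem}

We do not decide whether the general fibre of $\Gamma\to A$ is toric (cf.~\cite[Question 1.2]{Yo21}). Theorem \ref{main-str} reduces that question to varieties of klt type.

\begin{remark}[Comparison with earlier methods]
For arbitrary $X$, Yoshikawa \cite{Yo22} proved log canonicity in a valuative sense. Hashizume's theorem \cite{Ha} then gives a small lc modification, but $f$ does not visibly lift to it, since $f^*K_X$ need not be proportional to $K_X$. Moreover $f$ need not preserve any polarization, and $X$ may have no polarized endomorphism at all (Example \ref{exa-nonpol}).

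We therefore pass to the generic fibre of an equivariant fibration with fibres of smallest positive dimension. Either $f$ is log \'etale there, and a fundamental group has polynomial growth; or bend-and-break shows that $f$ is polarized there, and we remove the lc centres with a fixed point theorem on the dual complex.

Several ingredients come from elsewhere. The push-forward of boundaries is taken from \cite[Lemma 1.1]{FG}. Its use for endomorphisms, the notion of $f$-pair, and the boundary on the base of a Mori fibre space are due to Yoshikawa \cite{Yo21,Yo26}. The growth argument adapts that of Franks and Gromov for expanding maps \cite{Fr,Gr}; other results on log \'etale endomorphisms are in \cite{MYY}. Eigenvaluations go back to \cite{FJ}. They are constructed by other means, and extracted equivariantly, in \cite{LM,Yo26}.
\end{remark}

The two cases above are treated in Sections \ref{sec-etale} and \ref{sec-ram}. Section \ref{sec-fib} passes from the generic fibre to the total space. Theorems \ref{main-mmp}--\ref{main-fano} are proved in Section \ref{sec-proof}.

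\section{Preliminaries}

\begin{setup}{\bf Notation and terminology.}\label{nat}
Let $\kk$ be a finitely generated extension of $\C$. Its algebraic closure $\kb$ is isomorphic to $\C$ as a field. We follow \cite{KM} for singularities of pairs; these notions are unchanged by the extension $\kb/\kk$.

A {\it divisorial valuation} is a positive rational multiple of some $\ord_E$. If $K_F+\Theta$ is $\Q$-Cartier on a normal variety $F$, then $a_\Theta(v)$ denotes the log discrepancy, which is homogeneous in $v$. The pair is {\it sub-klt} if $a_\Theta>0$, whether or not $\Theta$ is effective. On a smooth model $Z$, we write $a_Z$ for the log discrepancy of $(Z,0)$. A sub-klt pair with log resolution $Z$ satisfies $a_\Theta\ge c\,a_Z$ for some $c>0$. We say that $(F,\Delta)$ is {\it of klt type} if $(F,\Theta)$ is klt for some $\Theta\ge\Delta$. For an lc pair, $\LC(F,\Theta)$ is the set of divisorial valuations with $a_\Theta(v)=0$.

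A {\it system} $(F,f)$ over $\kk$ consists of a normal, geometrically integral, projective $\kk$-variety $F$ of dimension $n>0$ and a finite surjective morphism of schemes $f:F\to F$. We require that $f$ lies over a $\C$-embedding $\kk\to\kk$ and that $f^*H-H$ is ample for some ample $H$. The main example is the generic fibre of a fibration which is equivariant for an int-amplified endomorphism; the base may be a point. We fix $0<\delta<1$ with $\delta f^*H-H$ ample. The {\it relative degree} is the integer $N>1$ such that $(f^*L)^n=NL^n$ for all $L$. For a valuation $v$, put $f_*v:=v\circ f^*$. A {\it model} of $(F,f)$ is a system with the same function field and the same map $f^*$ on it.

A system is {\it primitive} if no subfield $\kk\subseteq\KK\subseteq\kk(F)$ with $0<\operatorname{trdeg}_\kk\KK<n$ is stable under a power of $f^*$. We use this as follows. Extend $f^*$ to an algebraic closure of $\kk(F)$. Let $\KK\supseteq\kb$ be a subfield of this closure which is stable under $f^*$ and under the Galois group over $\kk(F)$. Then $\KK$ is algebraic over $\KK\cap\kk(F)$. So in the primitive case, $\operatorname{trdeg}_{\kb}\KK$ is $0$ or $n$.
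\end{setup}

We need the following results. They hold over $\kk$, by base change to $\kb$ or by applying their relative versions over a variety with function field $\kk$.

\begin{theorem}\label{thm-known}
Let $Y$ be a normal, geometrically integral, projective $\kk$-variety and $B$ a $\Q$-divisor with coefficients in $[0,1)$.
\begin{itemize}
\item[(1)] {\rm(\cite[Theorem 1.2]{Ha})} Suppose that $\sup_\Theta a_\Theta(v)\ge0$ for every divisorial $v$, where $\Theta\ge B$ and $K_Y+\Theta$ is $\Q$-Cartier. Then there is a small projective modification of $Y$ on which $K+B$ is relatively ample and the pair is lc.
\item[(2)] {\rm(\cite[Theorem 1.7]{HH})} Suppose that $(Y,B)$ is lc and $K_Y+B$ is not pseudo-effective. Then some $(K_Y+B)$-MMP ends with a contraction to a variety of smaller dimension over which $-(K+B)$ is ample. Each step is a diagram of birational morphisms $Y\to Z\leftarrow Y^+$, where $Y^+\to Z$ is small and both $-(K_Y+B)$ and $K_{Y^+}+B^+$ are ample over $Z$.
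\item[(3)] {\rm(cf.~\cite[Theorem 1.1]{Bi12})} Suppose that $(Y,B)$ is lc and $\ord_E\in\LC(Y,B)$. Then there is a projective birational morphism $Y_1\to Y$, with $Y_1$ normal, whose exceptional locus is $E$ and for which $-E$ is relatively ample.
\item[(4)] {\rm(\cite[Theorem 1.1]{Nk}, \cite[Proposition 11]{dFKX})} Suppose that $(Y,B)$ is lc but not klt and $-(K_Y+B)$ is ample. Then, on a log resolution over $\kb$, the divisors of log discrepancy zero have a contractible dual complex.
\end{itemize}
\end{theorem}

To obtain (3), take a $\Q$-factorial dlt model $(Y',B')$ containing $E$. By the cited theorem, $(Y',B'-E)$ has a good minimal model over $Y$. Let $Y_1$ be the ample model of $K_{Y'}+B'-E\sim_{\Q,Y}-E$. Every curve contracted by $Y_1\to Y$ is $E$-negative and so lies in $E$.

The next lemma is Nakayama's Chow reduction; cf.~\cite[\S4]{Na}.

\begin{lemma}\label{lem-chow}
Let $X$ be a normal projective variety and $\C\subseteq\KK\subseteq\C(X)$ a subfield which is algebraically closed in $\C(X)$. Then $\KK$ has a normal projective model $W$ with the following properties. The normalized graph $X_\KK$ of $X\dashrightarrow W$ is equi-dimensional over $W$. Every surjective endomorphism $h$ of $X$ with $h^*\KK\subseteq\KK$ induces surjective endomorphisms of $W$ and $X_\KK$, which are int-amplified if $h$ is.
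\end{lemma}
\begin{proof}
Let $W$ be the normalization of the closure of the family of general fibres in the Chow variety of $X$. Write $Z_b$ for the cycle given by $b\in W$. The graph is the support of the universal cycle, so it is equi-dimensional over $W$. There is an integer $e>0$ such that $h_*Z_b=eZ_{b'}$ for all $(b,b')$ in the closure of the graph of the induced rational self-map of $W$. So this closure is finite over the first factor, and the self-map is a morphism by Zariski's main theorem. Hence $h$ acts on $X_\KK$. The last assertion is \cite[Lemmas 3.4 and 3.5]{Me}.
\end{proof}

\begin{lemma}[cf.~\cite{MYY}]\label{lem-qfact}
Let $X$ be a projective variety of klt type. There is an $s>0$ such that, for every surjective endomorphism $h$, the power $h^s$ lifts to every small $\Q$-factorialization of $X$.
\end{lemma}
\begin{proof}
By \cite{BCHM}, $X$ has finitely many small projective modifications. They are the varieties $X(M):=\Proj_X\bigoplus_{m\ge0}\OO_X(mM)$ for Weil divisors $M$, and $V:=\Cl(X)_\Q/\Pic(X)_\Q$ has finite dimension. The variety $X(h^*M)$ is the normalization of $X(M)$ in the field extension given by $h$. So $X(M)\mapsto X(h^*M)$ is a well-defined self-map of a finite set. Taking norms shows that $h^*$ is injective on $V$, hence surjective. Thus this self-map is a permutation, and its order is bounded independently of $h$.
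\end{proof}

\section{Averages of boundaries}\label{sec-avg}

Let $h:F'\to F$ be a finite surjective morphism of normal projective varieties, lying over a finite extension of their ground fields. Let $d$ be the degree of the extension of function fields and $R_h$ the ramification divisor. For a $\Q$-divisor $\Theta$ on $F'$, put
$$h_\sharp:=\tfrac1d\,h_*,\qquad \Theta^\sharp:=h_\sharp(R_h+\Theta).$$
Then $h_\sharp h^*=\operatorname{id}$ and $K_F+\Theta^\sharp=h_\sharp(K_{F'}+\Theta)$. If $w$ is an extension to $F'$ of a divisorial valuation $v$ of $F$, let $p_w$ be its local degree divided by $d$. So $p_w>0$ and $\sum_wp_w=1$.

\begin{lemma}\label{lem-avg}
\begin{itemize}
\item[(1)] If $M$ is $\Q$-Cartier, then so is $h_\sharp M$, and $v(h_\sharp M)=\sum p_w\,w(M)$. If $M$ is ample, or ample over a base of $F$, then so is $h_\sharp M$.
\item[(2)] If $K_{F'}+\Theta$ is $\Q$-Cartier, then $a_{\Theta^\sharp}(v)=\sum p_w\,a_\Theta(w)$.
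\end{itemize}
\end{lemma}
\begin{proof}
Part (1) lists standard properties of the norm. For (2), write $K_F=\dv(\omega)$ and $K_{F'}=\dv(h^*\omega)$. If $v=c\ord_E$, put $\ell:=c(1+\ord_E\omega)$. By the Hurwitz formula, the same number is attached to $w$ and $h^*\omega$. So $a_{\Theta^\sharp}(v)=\ell-v(K_F+\Theta^\sharp)$ and $a_\Theta(w)=\ell-w(K_{F'}+\Theta)$. Now apply (1).
\end{proof}

In the rest of this section, $(F,f)$ is a system and $\deg M:=M\cdot H^{n-1}$. By Lemma \ref{lem-avg}, $\delta^mH-f_\sharp^mH$ is nef. For any Weil divisor $M$, the classes $cH\pm M$ are effective for $c\gg0$. Therefore
\begin{equation}\label{eq-decay}
\deg f^m_\sharp M=O(\delta^m).
\end{equation}

\begin{lemma}\label{lem-mult}
Let $\nu:Z\to F$ be a resolution. There is a constant $C$ such that $v(M)\le C(\deg M)\,a_Z(v)$ for all effective $\Q$-Cartier divisors $M$ on $F$ and all divisorial $v$.
\end{lemma}
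\begin{proof}
Let $H_Z$ be very ample on $Z$. The multiplicities of $\nu^*M$ are at most $\nu^*M\cdot H_Z^{n-1}$. This number is at most $C\deg M$, because the pseudo-effective classes of degree one form a compact set. Finally, an effective divisor on a smooth variety with all multiplicities at most $1$ is lc.
\end{proof}

A prime divisor $P$ is {\it totally periodic} if $f^{-s}(P)=P$ for some $s>0$. This holds for $P$ if and only if it holds for $f(P)$. If a finite set of prime divisors contains all components of the preimages of its members, then its members are totally periodic. In particular, a prime divisor on one model which is exceptional over another model is totally periodic.

If $(f^s)^*P=eP$, then $e>1$ by \eqref{eq-decay}. So each cycle of totally periodic prime divisors contains a component of $R_f$, and there are finitely many such divisors. We denote their sum by $D$.

\begin{definition}[cf.~{\cite[Definition 3.1]{Yo21}}]
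An {\it orbifold $f$-pair} is a pair $(F,\Delta)$ where $\Delta=\sum(1-1/m_P)P$ with positive integers $m_P$, no component of $\Delta$ is totally periodic, and
$$R:=R_f+\Delta-f^*\Delta\ge0.$$
The coefficient of $P$ in $R$ is $e_P/m_{f(P)}-1/m_P$, where $e_P$ is the ramification index. No divisor is assumed to be $\Q$-Cartier.
\end{definition}

The pair $(F,0)$ is an example. The notion is preserved by powers of $f$ and by strict transforms on other models. Fix an orbifold $f$-pair, and write $\Theta_m$ for the result of applying $\Theta\mapsto\Theta^\sharp$ to $\Theta$ a total of $m$ times. If $\Theta\ge\Delta$, then
\begin{equation}\label{eq-delta}
\Theta_m\ge\Delta_m=\Delta+\sum_{k=1}^mf_\sharp^kR.
\end{equation}

\begin{lemma}\label{lem-iter}
\begin{itemize}
\item[(1)] The coefficients of $\Delta_m$ are less than $1$, and those along $D$ tend to $1$.
\item[(2)] $\deg(K_F+\Delta+D)\le0$.
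\item[(3)] Let $K_F+\Theta$ be $\Q$-Cartier and let $Z$ be a resolution of $F$. Then $a_{\Theta_m}\ge-C\delta^ma_Z$ for a constant $C$.
\end{itemize}
\end{lemma}
\begin{proof}
The formula in Lemma \ref{lem-avg}(2) holds for prime divisors on $F$ without the $\Q$-Cartier assumption. So the coefficients stay below $1$. If $(f^s)^*P=eP$, the coefficient of $P$ in $\Delta_{sm}$ is $1-e^{-m}$. This proves (1). Part (2) follows, since $\deg(K_F+\Delta_m)\to0$ by \eqref{eq-decay}.

For (3), choose an effective Cartier divisor $M$ with $a_\Theta(w)\ge-w(M)$ for all $w$. Lemma \ref{lem-avg} gives $a_{\Theta_m}(v)\ge-v(f^m_\sharp M)$. Now use \eqref{eq-decay} and Lemma \ref{lem-mult}.
\end{proof}

It follows that negative coefficients along $D$ do no harm.

\begin{lemma}\label{lem-crit}
Suppose that $(F,\Lambda)$ is sub-klt and $\Lambda\ge\Delta$ outside $D$. Then $(F,\Delta)$ is of klt type.
\end{lemma}
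\begin{proof}
Choose $\Theta\ge\Delta$ with $K_F+\Theta$ $\Q$-Cartier. By \eqref{eq-delta} and Lemma \ref{lem-iter}(1), there is a rational $\epsilon>0$ such that $(1-\epsilon)\Theta_m+\epsilon\Lambda\ge\Delta$ for all $m\gg0$. On a log resolution $Z$ of $(F,\Lambda)$, we have $a_\Lambda\ge c\,a_Z$ with $c>0$. So this boundary has log discrepancy at least $(\epsilon c-C\delta^m)a_Z$, which is positive for $m\gg0$.
\end{proof}

A finite cover $h:\widetilde F\to F$, with $\widetilde F$ normal and integral, is {\it admissible} if its ramification indices over each prime divisor $P\not\subseteq D$ divide $m_P$. The ground field may be extended. We write $\widetilde D$ for the reduced preimage of $D$.

\begin{lemma}\label{lem-forms}
Suppose that an admissible cover satisfies one of the following.
\begin{itemize}
\item[(a)] A resolution of $\widetilde F$ has a non-zero regular $n$-form.
\item[(b)] There are $n$ algebraically independent units $u_1,\dots,u_n$ on $\widetilde F\setminus\widetilde D$.
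\end{itemize}
Then $(F,\Delta)$ is of klt type. In case {\rm(a)}, moreover, $D=0$, $K_{\widetilde F}\sim0$ and $\widetilde F$ has canonical singularities.
\end{lemma}
\begin{proof}
Write $h^*(K_F+\Delta+D)=K_{\widetilde F}+\widetilde\Delta+\widetilde D$. Admissibility gives $\widetilde\Delta\ge0$. Let $\omega$ be the given form in case (a), and $\bigwedge du_i/u_i$ in case (b). Then $\dv(\omega)+\widetilde D\ge0$. By Lemma \ref{lem-iter}(2), we get $\dv(\omega)+\widetilde D=0$ and $\widetilde\Delta=0$.

In case (a), this proves the last assertion, and we put $\widetilde\Lambda=0$. In case (b), the map $(u_i):\widetilde F\dashrightarrow(\PP^1)^n$ is \'etale at all codimension one points outside $\widetilde D$. Let $\widetilde\Lambda$ be the crepant pull-back of a klt boundary on $(\PP^1)^n$ which is $\Q$-linearly equivalent to $-K_{(\PP^1)^n}$.

In both cases, $K_{\widetilde F}+\widetilde\Lambda\sim_\Q0$, the pair $(\widetilde F,\widetilde\Lambda)$ is sub-klt, and $\widetilde\Lambda\ge0$ outside $\widetilde D$. By Lemma \ref{lem-avg}, $\Lambda:=h_\sharp(R_h+\widetilde\Lambda)$ is sub-klt. Outside $D$ we have $\Lambda\ge h_\sharp R_h=\Delta$, because $\widetilde\Delta=0$. So Lemma \ref{lem-crit} applies.
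\end{proof}

\section{Log \'etale case}\label{sec-etale}

In this section, $f$ is an int-amplified endomorphism of a normal projective variety $X$. Let $\pi:X\to W$ be a surjective morphism with connected fibres onto a normal projective variety of smaller dimension, with $\pi\circ f=g\circ\pi$. Let $F$ be the generic fibre and $(F,\Delta)$ an orbifold $f$-pair. We assume $\Supp R\subseteq D$. In other words,
\begin{equation}\label{eq-etale}
e_P=m_{f(P)}/m_P\qquad\text{for all }P\not\subseteq D.
\end{equation}
The same then holds for all powers of $f$.

\begin{lemma}\label{lem-growth}
There is an admissible cover $\widetilde F$ such that either a resolution of $\widetilde F$ has a non-zero regular $1$-form, or $\widetilde F\setminus\widetilde D$ has a non-constant unit.
\end{lemma}
\begin{proof}
Let $X^\circ\subseteq X$ be the open set where $\pi$ is a submersion of smooth varieties, with the closures of $D$ and $\Supp\Delta$ removed. Take $H$ ample on $X$ with $\delta f^*H-H$ ample. Let $\omega$ be a Fubini--Study form in its class, and let $d:=\deg f$.

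The dynamical degree of $f$ in codimension $\dim X-1$ is at most $\delta d<d$. So Guedj's theorem \cite{Gu} applies on a resolution of $X$: for almost every $x$, the uniform measures on $f^{-k}(x)$ converge to a probability measure which gives no mass to proper subvarieties. Hence there is a compact set $\Xi\subseteq X^\circ$ such that, for almost every $x$,
\begin{equation}\label{eq-equi}
\Xi\text{ contains at least half of }f^{-k}(x)\text{ for all }k\gg0.
\end{equation}
Choose $\epsilon>0$ such that every loop of length less than $2\epsilon$, which starts in $\Xi$ and lies in a fibre of $X^\circ\to W$, is contractible in that fibre.

Choose $b\in W$ generic over a countable field of definition of all the data, and such that \eqref{eq-equi} holds for almost every $x\in X_b$. A field isomorphism $\kb\cong\C$ identifies $(F_{\kb},\Delta,D)$ with $(X_b,\Delta_b,D_b)$. For $b'\in g^{-k}(b)$, the map $f^k:X_{b'}\to X_b$ has degree $N^k$ and satisfies \eqref{eq-etale}. By purity it is \'etale over $X_b^\circ$, and the preimage of $X_b^\circ$ lies in $X_{b'}^\circ$.

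Let $\Pi$ be the quotient of $\pi_1(X_b^\circ)$ by the $m_P$-th powers of the meridians of the components $P$ of $\Delta_b$. By \eqref{eq-etale}, the monodromy of $X_{b'}\to X_b$ factors through $\Pi$. It is transitive on $N^k$ points, so $\Pi$ is infinite. By \eqref{eq-etale} again, $f^k$ induces a homomorphism $\pi_1(X^\circ_{b'})\to\Pi$.

{\it We claim that $\Pi$ has polynomial growth.} On $X^\circ_b$ consider the forms
$$\omega_k:=d^{-k}\sum_{b'\in g^{-k}(b)}(f^k|_{X_{b'}})_*\omega.$$
Computing intersection numbers on the fibres, we find
$$\int\omega_k\wedge\omega^{n-1}=N^{-k}H\cdot((f^k)^*H)^{n-1}\le\delta^kH^n.$$
Fix $\rho$ with $\sqrt\delta<\rho<1$. Then $u:=\sum_k\rho^{-2k}\operatorname{tr}_\omega\omega_k$ is integrable on $X_b^\circ$.

Take finitely many smooth loops generating $\pi_1(X_b^\circ)$. Move them by a finite-dimensional family $\psi_t$ of diffeomorphisms such that $t\mapsto\psi_t(y)$ is a submersion for each point $y$ of the loops. By Fubini's theorem, we may assume that $\sqrt u$ is integrable along each loop and that the base point $x$ satisfies \eqref{eq-equi}. By the Cauchy--Schwarz inequality, the $d^k$ lifts of a generator under $f^k$ have average length at most $C\rho^k$. Each generator permutes $f^{-k}(x)$. So the lifts of a word of length at most $\ell$ have average length at most $C\ell\rho^k$.

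Put $\ell_k:=\lfloor\epsilon/(4C\rho^k)\rfloor$, and represent each element of the ball of radius $\ell_k$ in $\Pi$ by one shortest word. Among the pairs formed by such a word and a starting point in $f^{-k}(x)$, at most a quarter give a lift of length at least $\epsilon$. So for $k\gg0$ there is a point $y\in\Xi\cap f^{-k}(x)$ from which at least half of the words have lifts shorter than $\epsilon$. If two of these lifts have the same end point, they are homotopic in $X^\circ_{\pi(y)}$, and the two words are equal in $\Pi$. Hence the ball has at most $2N^k$ elements. Since $\ell_k$ is comparable to $\rho^{-k}$, the claim follows.

By Gromov's theorem \cite{Gr}, $\Pi$ is virtually nilpotent. As it is infinite, a subgroup of finite index maps onto $\Z$. This subgroup defines an admissible cover of $X_b$. Let $U$ be the smooth locus of the cover minus the preimage of $D_b$. The meridians over $\Delta_b$ are torsion in $\Pi$, so the map to $\Z$ factors through $\pi_1(U)$. Thus $H^1(U,\Q)\ne0$. If a smooth compactification of $U$ has no regular $1$-form, the Gysin sequence gives a non-zero principal divisor supported on its boundary, hence a non-constant unit.
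\end{proof}

\begin{proposition}\label{prop-etale}
If $(F,f)$ is primitive and $\Supp R\subseteq D$, then $(F,\Delta)$ is of klt type.
\end{proposition}
\begin{proof}
Work in an algebraic closure of $\kk(F)$. By Abhyankar's lemma and \eqref{eq-etale}, admissible covers are closed under conjugates, composita and pull-back by $f$. Let $\KK_1$ be generated over $\kb$ by the function fields of the images of their Albanese maps. Let $\KK_2$ be generated over $\kb$ by the units on all the $\widetilde F\setminus\widetilde D$. Both fields are stable under $f^*$ and under the Galois group. By Lemma \ref{lem-growth} and \ref{nat}, one of them has transcendence degree $n$. Then a single admissible cover satisfies (a) or (b) of Lemma \ref{lem-forms}, respectively.
\end{proof}

\section{Ramified case}\label{sec-ram}

The aim of this section is the following.

\begin{proposition}\label{prop-ram}
Let $(F,f)$ be a primitive system and $(F,\Delta)$ an orbifold $f$-pair with $\Supp R\not\subseteq D$. Then $(F,\Delta)$ is of klt type.
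\end{proposition}

If the Albanese map of $F_{\kb}$ is not constant, then it is generically finite by primitivity, and Lemma \ref{lem-forms}(a) applies. So we assume throughout this section that it is constant. Then $\Cl(Y)_\R$ has finite dimension for every model $Y$, and numerical and $\Q$-linear equivalence agree for $\Q$-Cartier divisors. The closure of the effective cone in $\Cl(Y)_\R$ contains no line. Indeed, if $H$ is very ample and $P$ is a prime divisor, then $(\deg P)H-P$ is effective. So the strict transforms of the divisors $P/\deg P$ on a resolution have bounded classes.

\begin{lemma}\label{lem-pol}
After $f$ is replaced by a power, $f^*H\sim_\Q qH$ for some ample $H$ and some integer $q>1$.
\end{lemma}
\begin{proof}
By the Perron--Frobenius theorem for cones \cite{Bk}, there is a non-zero linear form $\gamma$ on $\Cl(F)_\R$, non-negative on effective classes, with $\gamma\circ f^*=\lambda\gamma$. It is positive on big classes. Since $f^*H-H$ is ample, $\lambda>1$.

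{\it Step 1: $\gamma(K_F)<0$.} Let $\KK$ be the set of rational functions whose polar divisors are killed by $\gamma$. The zero divisor of a non-zero element is then killed too, so $\KK$ is a field. It is stable under $f^*$. Its transcendence degree is less than $n$, since $\gamma$ kills no big divisor. By primitivity, $\KK=\kk$. So the prime divisors killed by $\gamma$ are linearly independent in $\Cl(F)_\Q$, hence finite in number, hence totally periodic. Therefore $0<\gamma(R)=(1-\lambda)\gamma(K_F+\Delta)$, and $\gamma(K_F)<0$.

{\it Step 2: $\gamma$ is positive on non-zero nef classes.} Otherwise, applying \cite{Bk} to the nef classes killed by $\gamma$, we get a nef eigenvector $L\neq0$ of $f^*$ with $\gamma(L)=0$. Let $Z$ be a resolution of $F_{\kb}$. By push-forward and Galois averaging, $\gamma$ defines a linear form on $N^1(Z)$ which is non-negative on effective classes. By \cite{BDPP}, it is a limit of positive combinations of curves moving in covering families.

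Put $c:=-\gamma(K_F)/(2\gamma(H))>0$. For $\epsilon>0$, the form $\gamma$ is negative on $K_Z+\frac c\epsilon(L+\epsilon H)$. So some covering family of curves $C$ satisfies $-K_Z\cdot C>\frac c\epsilon(L+\epsilon H)\cdot C$. By the Miyaoka--Mori theorem \cite[II.5.8]{Ko}, a general point of $Z$ lies on a rational curve $C'$ with
$$(L+\epsilon H)\cdot C'\le 2n\,\frac{(L+\epsilon H)\cdot C}{-K_Z\cdot C}\le\frac{2n\epsilon}{c}.$$
The images of these curves in $F_{\kb}$ have degree at most $2n/c$. So they lie in finitely many numerical classes, independently of $\epsilon$. For small $\epsilon$ we conclude that $L\cdot C'=0$.

Consider the nef reduction of $L$ (\cite{BCE}; see \cite[\S2]{CTX} for $\R$-divisors). It is an almost holomorphic fibration such that $L$ is numerically trivial on its general fibres, and it contracts every $L$-trivial curve through a very general point. Its base has dimension less than $n$ by the above, and positive dimension since $L\ne0$. The function field of the base consists of the functions which are constant on the $L$-trivial curves through very general points. So it is stable under $f^*$ and under the Galois group. This contradicts primitivity.

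{\it Step 3.} By Step 2, the nef classes $\lambda^{-k}(f^*)^kH$, $k\in\Z$, are bounded. Their self-intersections are $(N/\lambda^n)^kH^n$, so $\lambda^n=N$. Replacing $f$ by $f^n$, we may assume that $q:=\lambda$ is an integer. For any divisor $M$, the classes $mH\pm M$ are effective for $m\gg0$. It follows that $f^*/q$ generates a relatively compact group of automorphisms of $\Cl(F)_\R$. The average of $H$ over the closure of this group is ample and fixed. The fixed subspace is rational, so it contains a rational ample class.
\end{proof}

We call a $\Q$-divisor $M$ an {\it eigendivisor} if $f^*M\sim_\Q qM$. A model is {\it polarized} if it has an ample eigendivisor. As in Step 3, $f^*/q$ generates a relatively compact group on $\Cl(Y)_\R$ for each polarized model $Y$. We freely replace $(f,q)$ by $(f^s,q^s)$.

Let $Y'\to Y$ be a small modification on which an eigendivisor $M$ is relatively ample. Then $Y'$ is again a polarized model. Indeed, the normalization of $Y'$ in the field extension given by $f$ is small over $Y$, and $f^*M$ is relatively ample on it, so it equals $Y'$.

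\begin{definition}
A {\it good pair} is an lc pair $(Y,B)$ on a polarized model such that:
\begin{itemize}
\item[(i)] $B$ has coefficients less than $1$, and is at least the strict transform of $\Delta$;
\item[(ii)] $K_Y+B$ is an eigendivisor and is not pseudo-effective;
\item[(iii)] $v\in\LC(Y,B)$ if and only if $f_*v\in\LC(Y,B)$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem-good}
A good pair exists.
\end{lemma}
\begin{proof}
The operator $f_\sharp=(f^*)^{-1}$ on $\Cl(F)_\Q$ is semisimple, with eigenvalues of modulus $1/q$. Remove the factor $x-1/q$ from its minimal polynomial. What remains has no root in $[0,\infty)$. By P\'olya's theorem, its product with a high power of $1+x$ has positive coefficients. Normalize this product to $\sum_{k=0}^rc_kx^k$ with $\sum c_k=1$, and put $B:=\sum c_k\Delta_k$.

Then $K_F+B\sim_\Q\sum c_kf_\sharp^k(K_F+\Delta)$ is an eigendivisor. It has negative degree with respect to an ample eigendivisor, because $0<\deg R=(1-q)\deg(K_F+\Delta)$. By \eqref{eq-delta} and Lemma \ref{lem-iter}, Theorem \ref{thm-known}(1) applies to $(F,B)$. It gives an lc pair $(Y,B)$ on a polarized model satisfying (i) and (ii).

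On $Y$, the divisor $M:=B^\sharp-B=\sum c_kf_\sharp^{k+1}R$ is effective and $\Q$-Cartier. For $v\in\LC(Y,B)$, Lemma \ref{lem-avg} gives
$$0=a_B(v)=v(M)+\sum_{f_*w=v}p_w\,a_B(w).$$
So each $w$ lies in $\LC(Y,B)$, and no lc centre lies in $\Supp M$. In particular every lc centre is the image of an lc centre. As there are finitely many, $f$ permutes them.

Conversely, let $w\in\LC(Y,B)$ have centre $S$. Neither $S$ nor $f(S)$ lies in $\Supp M$, and $\Supp M$ contains $\Supp(B-\Delta)$ and $f(\Supp R)$. So $R_f+B-f^*B$ vanishes near the generic point of $S$. Hence $a_B(f_*w)=a_B(w)=0$.
\end{proof}

\begin{lemma}\label{lem-run}
Given a good pair, there is a good pair $(Y,B)$, with at most as many lc centres, such that $-(K_Y+B)$ is ample.
\end{lemma}
\begin{proof}
Run the MMP of Theorem \ref{thm-known}(2). Let $Y\to Z$ be one of its contractions, and suppose that $(Y,B)$ is good. Let $H$ be an ample eigendivisor. For small $\epsilon>0$, the contracted face of $\overline{\operatorname{NE}}(Y_{\kb})$ is $(K_Y+B+\epsilon H)$-negative. By the cone theorem \cite{Fu}, there are finitely many $(K_Y+B+\epsilon H)$-negative extremal rays, and $f$ permutes them. So a power of $f$ preserves the face and descends to a finite self-map of $Z$.

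If $\dim Z<n$, then $Z$ is a point by primitivity, and we are done. Otherwise $Z$ is a polarized model, as one sees by averaging an ample class. Hence so is the next variety $Y^+$, and $(Y^+,B^+)$ satisfies (i) and (ii).

By \cite[Lemma 3.38]{KM}, the function $\eta:=a_{B^+}-a_B$ is non-negative. It vanishes at $v$ only if $Y\dashrightarrow Y^+$ is an isomorphism at the generic point of the centre of $v$. So the number of lc centres does not increase. Finally, $\eta(v)=v(K_Y+B)-v(K_{Y^+}+B^+)$, so (ii) gives $\eta(f_*v)=q\,\eta(v)$. Thus (iii) holds for $(Y^+,B^+)$.
\end{proof}

\begin{lemma}\label{lem-fix}
Let $(Y,B)$ be a good pair which is not klt, with $-(K_Y+B)$ ample. After $f$ is replaced by a power, there is a $v\in\LC(Y,B)$ with $f_*v=qv$.
\end{lemma}
\begin{proof}
By (iii), we may assume that $f$ fixes each lc centre. Take a log resolution $\nu:Z\to Y$. Let $E_1,\dots,E_l$ be its divisors of log discrepancy zero; we may assume that all their non-empty intersections are irreducible. The elements of $\LC(Y,B)$ are the monomial valuations in the $E_j$ with rational weights. So $v\mapsto(v(E_j))_j$ identifies $\LC(Y,B)$ with the non-zero rational points of a union $\Sigma$ of faces of $\R^l_{\ge0}$. Put $|v|:=\sum v(E_j)=a_Z(v)$. The polyhedron $\Sigma_1:=\{v\in\Sigma:|v|=1\}$ is a finite quotient of the dual complex over $\kb$. By Theorem \ref{thm-known}(4), it has the rational homology of a point.

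Write $E_j$ as a difference of very ample divisors. Then $(f_*v)(E_j)$ takes the form $\min_iv(s_i)-\min_iv(t_i)$ for finitely many rational functions $s_i,t_i$. Hence $f_*$ extends to a continuous, rational, piecewise linear map $\Phi:\Sigma\to\Sigma$. We claim that
\begin{equation}\label{eq-conf}
C^{-1}q^k|v|\le|\Phi^kv|\le Cq^k|v|\qquad(v\in\Sigma,\ k\ge1).
\end{equation}
Here and below, $C$ denotes positive constants independent of $v$ and $k$. It suffices to treat rational $v$.

Let $M$ be an effective ample Cartier eigendivisor containing all lc centres. By Lemma \ref{lem-mult}, $|v|\le v(M)\le C|v|$ on $\LC(Y,B)$. So $|\Phi^kv|$ is comparable to $v((f^k)^*M)$. The upper bound now follows from Lemma \ref{lem-mult}.

For the lower bound, let $v_j:=\ord_{E_j}$. By Lemmas \ref{lem-avg} and \ref{lem-mult},
$$\sum_{f^k_*w=v_j}p_w\,w(M)=v_j(f^k_\sharp M)\le Cq^{-k}.$$
So some $w\in\LC(Y,B)$ with $f^k_*w=v_j$ has $|w|\le Cq^{-k}$. The valuations $w$ and $v_j$ have the same centre on $Y$; let $\OO$ be its local ring. Let $S$ be the stratum of $\sum E_i$ which is the centre of $w$ on $Z$. Then $w\le|w|\ord_S$ on $\OO$. By Izumi's theorem \cite{Re}, any two divisorial valuations centred at the maximal ideal of $\OO$ are comparable. There are finitely many strata, so $w\le C|w|v_j$ on $\OO$. Therefore
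$$1\le v_j(M)=w((f^k)^*M)\le Cq^{-k}v_j((f^k)^*M).$$
This says that $\nu^*(f^k)^*M\ge C^{-1}q^k\sum E_j$, which proves \eqref{eq-conf}.

By the Lefschetz fixed point theorem, $v\mapsto\Phi v/|\Phi v|$ has a fixed point on $\Sigma_1$. Its eigenvalue is $q$ by \eqref{eq-conf}. So $\{v\in\Sigma:\Phi v=qv\}$ is a non-zero finite union of rational polyhedral cones, and it has a non-zero rational point.
\end{proof}

\begin{lemma}\label{lem-extract}
In the situation of Lemma \ref{lem-fix}, there is a good pair with fewer lc centres.
\end{lemma}
\begin{proof}
Let $v=\ord_E$ be given by Lemma \ref{lem-fix}, and let $\sigma:Y_1\to Y$ be given by Theorem \ref{thm-known}(3). Let $H$ be an ample eigendivisor on $Y$, and choose a rational $t>0$ with $L:=\sigma^*H-tE$ ample. Since $f_*v=qv$, pull-back by $f$ maps $H^0(mL)$ into $H^0(mqL)$ for divisible $m$.

Resolve the rational self-map $f$ of $Y_1$ by a birational morphism $\alpha:Z\to Y_1$, and put $\beta:=f\circ\alpha$. Then $q\alpha^*L\sim_\Q\beta^*L+M$ with $M\ge0$. The nef divisors $q\alpha^*L$ and $\beta^*L$ have the same volume, because $N=q^n$. Subtracting a non-zero effective divisor from a nef and big divisor lowers the volume \cite[Theorem A]{FKL}. So $M=0$. Thus $\alpha$ and $\beta$ contract the same curves, and $f$ is a finite morphism on $Y_1$. So $Y_1$ is a polarized model. As $E$ is its only exceptional divisor over $Y$, we have $f^*E=qE$.

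Let $B_1$ be the strict transform of $B$. Then $K_{Y_1}+B_1=\sigma^*(K_Y+B)-E$, and
$$\LC(Y_1,B_1)=\{w\in\LC(Y,B): w(E)=0\}.$$
So $(Y_1,B_1)$ is good. Its lc centres correspond to distinct lc centres of $(Y,B)$ other than $\sigma(E)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-ram}]
By Lemmas \ref{lem-good}, \ref{lem-run} and \ref{lem-extract}, there is a good pair $(Y,B)$ which is klt, with $-(K_Y+B)$ ample. Choose $B'\ge B$ such that $(Y,B')$ is klt and $K_Y+B'\sim_\Q0$. Its crepant transform $(F,\Lambda)$ is sub-klt. Every prime divisor of $F$ outside $D$ is a divisor on $Y$, so $\Lambda\ge\Delta$ outside $D$. Now apply Lemma \ref{lem-crit}.
\end{proof}

\section{Equivariant fibrations}\label{sec-fib}

Let $f$ be an int-amplified endomorphism of a normal projective variety $X$, and let $(X,\Delta)$ be an orbifold $f$-pair. Let $\pi:X\to W$ be a surjective morphism with connected fibres onto a normal projective variety of positive dimension, with $\pi\circ f=g\circ\pi$. Then $g$ is int-amplified by \cite[Lemma 3.4]{Me}.

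The generic fibre is geometrically integral, so $f^*\C(X)$ and $\C(W)$ are linearly disjoint over $g^*\C(W)$. Counting embeddings into an algebraic closure, we get the following for a divisorial valuation $v$ of $X$ which is non-trivial on $\C(W)$:
\begin{equation}\label{eq-disj}
p_u=\sum_{f_*w=v,\ w|_W=u}p_w\qquad\text{whenever }g_*u=v|_W.
\end{equation}

For Mori fibre spaces, the next lemma is in \cite[\S3]{Yo21}.

\begin{lemma}\label{lem-base}
Let $Q$ be a prime divisor on $W$ which is not totally periodic. Then exactly one prime divisor $P$ of $X$ dominates $Q$, and $P$ is not totally periodic. Put $m_Q:=\mu_Pm_P$, where $\mu_P$ is the multiplicity of $P$ in $\pi^*Q$. Put $m_Q:=1$ for totally periodic $Q$. Then $\Delta_W:=\sum(1-1/m_Q)Q$ defines an orbifold $g$-pair. After $f$ is replaced by a power, $R_W:=R_g+\Delta_W-g^*\Delta_W$ has the following property: every prime divisor in $\pi^{-1}(\Supp R_W)$ is a component of $R$.
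\end{lemma}
\begin{proof}
Over all but finitely many prime divisors of $W$ there is a single prime divisor, and it has $\mu_P=m_P=1$. The backward orbit of $Q$ is infinite, so it contains such a divisor $Q'$. By \eqref{eq-disj}, each divisor dominating $Q$ is the image of the divisor dominating $Q'$. So $P$ is unique. Its backward orbit is infinite too.

Let $g(Q')=Q$, and let $P'$ dominate $Q'$. Then $\mu_{P'}e_{Q'}=\mu_Pe_{P'}$, and hence
$$\mu_{P'}\Big(\frac{e_{Q'}}{m_Q}-\frac1{m_{Q'}}\Big)=\frac{e_{P'}}{m_P}-\frac1{m_{P'}}.$$
So $R_W\ge0$, and $P'\subseteq\Supp R$ if $Q'\subseteq\Supp R_W$.

The other prime divisors in $\pi^{-1}(\Supp R_W)$ either dominate a totally periodic divisor or have image of codimension at least two. The divisors of these two kinds form a finite set closed under preimages, so they are totally periodic. They are components of $R$ once $f$ fixes each of them.
\end{proof}

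\begin{proposition}\label{prop-vert}
Suppose that $W$ is $\Q$-factorial, that $(W,\Delta_W)$ is klt, and that the generic fibre of $(X,\Delta)\to W$ is of klt type. Then $(X,\Delta)$ is of klt type.
\end{proposition}
\begin{proof}
Replace $f$ by a power as in Lemma \ref{lem-base}. Extend a klt boundary on the generic fibre to a divisor $\Theta'\ge\Delta$ on $X$. Add $\frac1m$ times a general member of $|tH-m(K_X+\Theta')|$, where $m$ is large and divisible and $t\gg0$. We get $\Theta\ge\Delta$ such that $K_X+\Theta$ is $\Q$-Cartier and $(X,\Theta)$ is klt over the generic point of $W$.

Call a divisorial valuation $w$ {\it vertical} if $w|_W$ is non-trivial; then $w|_W$ is divisorial. We claim that there are a rational $c>0$ and an effective Cartier divisor $M$ on $W$ with
\begin{equation}\label{eq-rel}
a_\Theta(w)\ge c\,a_{\Delta_W}(w|_W)-w(\pi^*M)\qquad\text{for all vertical }w.
\end{equation}
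Take a resolution $W_1$ of $W$ and a log resolution $Z$ of $(X,\Theta)$ mapping to $W_1$. Let $\mathfrak j$ be the ideal of maximal minors of the differential of $Z\to W_1$. Pull back a local volume form of $W_1$ and wedge it with regular forms on $Z$. Since logarithmic forms pull back to logarithmic forms, this gives $a_Z(w)+w(\mathfrak j)\ge a_{W_1}(w|_W)$. By generic smoothness, the zero set of $\mathfrak j$ does not dominate $W$. So for a large effective Cartier divisor $M_0$ on $W$ and some $c\in(0,1)$, we have
\begin{gather*}
w(\mathfrak j)\le w(\pi^*M_0),\qquad a_\Theta(w)\ge c\,a_Z(w)-w(\pi^*M_0),\\
a_{W_1}(w|_W)\ge a_{\Delta_W}(w|_W)-w(\pi^*M_0).
\end{gather*}
This proves \eqref{eq-rel} with $M=3M_0$. Decreasing $c$, we may also assume $R\ge c\,\pi^*R_W$, by Lemma \ref{lem-base}.

Put $S_m:=\sum_{k=1}^mg_\sharp^kR_W$ and $\Theta'':=\Theta_m-c\,\pi^*S_m$. By \eqref{eq-disj}, $f_\sharp\pi^*=\pi^*g_\sharp$. So \eqref{eq-delta} gives $\Theta''\ge\Delta$.

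If $v$ is not vertical, then neither are its extensions, and $a_{\Theta''}(v)=a_{\Theta_m}(v)>0$ by Lemma \ref{lem-avg}. Suppose that $v$ is vertical, and let $u:=v|_W$. Average \eqref{eq-rel} over all $w$ with $f^m_*w=v$. By \eqref{eq-disj} and Lemma \ref{lem-avg}, applied on $X$ and on $W$,
$$a_{\Theta_m}(v)\ge c\,a_{\Delta_W+S_m}(u)-u(g^m_\sharp M).$$
That is, $a_{\Theta''}(v)\ge c\,a_{\Delta_W}(u)-u(g^m_\sharp M)$. Since $(W,\Delta_W)$ is klt, Lemma \ref{lem-mult} and \eqref{eq-decay} bound the last term by $C\delta^ma_{\Delta_W}(u)$. So $(X,\Theta'')$ is klt for $m\gg0$.
\end{proof}

\begin{theorem}\label{thm-model}
Let $f$ be an int-amplified endomorphism of a normal projective variety $X$, and let $(X,\Delta)$ be an orbifold $f$-pair. Then there is a birational morphism $X'\to X$ from a $\Q$-factorial projective variety, to which a power of $f$ lifts, such that $(X',\Delta')$ is klt. Here $\Delta'$ is the strict transform of $\Delta$.
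\end{theorem}
\begin{proof}
We use induction on $\dim X$, the case of a point being trivial. Consider the subfields $\C\subseteq\KK\subseteq\C(X)$ of transcendence degree less than $\dim X$ which are stable under a power of $f^*$. Choose one of maximal transcendence degree, and replace it by its algebraic closure in $\C(X)$. By Lemma \ref{lem-chow}, we may assume that it comes from an equivariant morphism $\pi:X\to W$.

Apply the induction hypothesis to $(W,\Delta_W)$. Replace $W$ by the resulting model, and $X$ by the normalized graph of the map to it. Only totally periodic divisors are created, so the divisor of Lemma \ref{lem-base} is replaced by its strict transform. Thus we may assume that $W$ is $\Q$-factorial and $(W,\Delta_W)$ is klt.

The generic fibre of $\pi$ is primitive by the choice of $\KK$. With the restriction of $\Delta$, it is of klt type by Propositions \ref{prop-etale} and \ref{prop-ram}. Hence $(X,\Delta)$ is of klt type; when $\dim W>0$, this is Proposition \ref{prop-vert}. Take a small $\Q$-factorialization and apply Lemma \ref{lem-qfact}.
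\end{proof}

\section{Proof of Theorems \ref{main-mmp}--\ref{main-fano}}\label{sec-proof}

\begin{proof}[Proof of Theorem \ref{main-str}]
Let $\KK\subseteq\C(X)$ consist of the functions which are algebraic over the function field of the image of the Albanese map of some quasi-\'etale cover of $X$. Quasi-\'etale covers are closed under composita and under pull-back by surjective endomorphisms. So $\KK$ is a field, algebraically closed in $\C(X)$, and stable under every surjective endomorphism. Let $X^\flat:=X_\KK\to W$ be given by Lemma \ref{lem-chow}. Every surjective endomorphism of $X$ acts on $X^\flat$ and on $W$.

Apply Theorem \ref{thm-model} to $(X^\flat,0)$ to get $X'\to X^\flat$. The lifted endomorphism is int-amplified. By \cite[Theorem 1.3]{Yo21}, there is a quasi-\'etale cover $V\to X'$ such that the Albanese morphism $V\to A_1$ is a fibre space and $V$ is of Fano type over $A_1$. The extension $\C(V)/\C(X)$ is unramified along the prime divisors of $X$. So there is a Galois quasi-\'etale cover $\widehat X\to X$ with $\C(V)\subseteq\C(\widehat X)$, and we choose it with Albanese image of the largest possible dimension.

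Let $A$ be the normalization of $W$ in the algebraic closure of $\KK$ in $\C(\widehat X)$. Then $A\to W$ is Galois; call its group $G$. The function field of the Albanese image of $\widehat X$ is Galois stable, hence algebraic over $\KK$. So $\C(A)$ is a finite extension of it, and $\C(A_1)\subseteq\C(A)$.

{\it We claim that $A$ is an abelian variety and that $W$ has no totally periodic prime divisor.} We may assume $\dim W>0$. Let $Q\subseteq W$ and $P\subseteq X^\flat$ be as in Lemma \ref{lem-base}. As $P$ is not totally periodic, it is a divisor on $X$, so $\C(X)\C(A)$ is unramified along $P$. Since $\C(X)$ and $\C(A)$ are linearly disjoint over $\KK$, the ramification indices of $A\to W$ over $Q$ divide $\mu_P=m_Q$. So $A\to W$ is admissible for $(W,\Delta_W)$.

The variety $A$ has a generically finite map to an abelian variety, so it satisfies Lemma \ref{lem-forms}(a). Hence $W$ has no totally periodic prime divisor, and $A$ is canonical with $K_A\sim0$. Its Albanese map is then a morphism, and it is birational onto the Albanese variety by \cite[Theorem 1]{Ka}. Since $K_A\sim0$ and the target is smooth, it is an isomorphism. The claim is proved.

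Let $\Gamma$ and $\widetilde X$ be the normalizations of $X^\flat$ and $X$ in $\C(X)\C(A)$. These covers are Galois with group $G$, and $\widetilde X\to X$ is quasi-\'etale. The morphism $\Gamma\to A$ is equi-dimensional with connected fibres. The morphism $\Gamma\to\widetilde X\times A$ is finite, so $\Gamma$ is the normalized graph of $\widetilde X\dashrightarrow A$. A branch divisor of $\Gamma\to X^\flat$ cannot dominate $W$. By equi-dimensionality it dominates a divisor of $W$. By the claim and Lemma \ref{lem-base}, it is then a divisor on $X$, which is impossible. So $\Gamma\to X^\flat$ is quasi-\'etale.

Let $V\to W_1\to W$ be the Stein factorization. The rational map $W_1\dashrightarrow A_1$ becomes a morphism on the finite cover $A$ of $W_1$, so it is a morphism. Hence $V$ is of Fano type over $W_1$, and so over $W$. This property passes to birational images \cite[\S2.1]{Yo21}, to finite images by Lemma \ref{lem-avg}, and to quasi-\'etale covers. So $X^\flat$ is of Fano type over $W$, and $\Gamma$ is of Fano type over $A$. The general fibres of $\Gamma\to A$ are then rationally connected \cite{HM}, so $\widetilde X\dashrightarrow A$ is the Albanese map. This proves (1), (3) and the first part of (2).

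If an open set $U\subseteq X$ is of klt type, then so is its preimage in $\widetilde X$. The map to $A$ is a morphism on this preimage by \cite{HM}, since $A$ contains no rational curve. So $X\dashrightarrow W$ is a morphism on $U$, and $X^\flat\to X$ is an isomorphism over $U$. The converse holds because $X^\flat$ is of klt type.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-mmp}]
Let $X'$ be a small $\Q$-factorialization of $X^\flat$. It is klt. Part (1) follows from Theorem \ref{main-str}(3) and Lemma \ref{lem-qfact}. The lift of $f^s$ is int-amplified, so (2) follows from \cite[Theorem 1.10]{Me} applied to $X'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-cy}]
Let $X'\to X$ be as in Theorem \ref{main-mmp}. By \cite[Corollary 1.3]{Yo26}, there is an lc pair $(X',\Theta')$ with $K_{X'}+\Theta'\sim_\Q0$. Let $\Theta$ be the push-forward of $\Theta'$. Then $K_X+\Theta\sim_\Q0$ and the two pairs are crepant, so $(X,\Theta)$ is lc.
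\end{proof}

\begin{proof}[Proof of Theorem \ref{main-fano}]
Suppose that $\pi_1(X_{\reg})$ is finite. Then a resolution of $\widetilde X$ has finite fundamental group, so $A$ is a point. By the proof of Theorem \ref{main-str}, $X=X^\flat$ is of Fano type. The converse is Braun's theorem \cite{Br}.

If $X$ is of Fano type, its effective cone is rational polyhedral \cite{BCHM}. A power of $f^*$ fixes each extremal ray, so it is diagonalizable over $\Q$. Its eigenvalues are positive rational algebraic integers, and they exceed $1$ by \eqref{eq-decay}.
\end{proof}

\section{Some examples}\label{sec-exa}

The MMP of $X$ itself need not end with a $Q$-abelian variety, even when $X$ is Gorenstein.

\begin{example}\label{exa-join}
Let $E\subseteq\PP^2$ be a smooth Weierstrass cubic. Let $X\subseteq\PP^5$ be the join of two copies of $E$ lying in disjoint planes. Multiplication by $2$ lifts to the homogeneous coordinate ring of $E$, so it induces a polarized endomorphism of $X$. The threefold $X$ is a complete intersection of two cubics, so $K_X\sim0$. It is covered by lines, so it is not $Q$-abelian. Here $X^\flat$ is the family of joining lines, a $\PP^1$-bundle over $A=E\times E$.
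\end{example}

There are varieties covered by our theorems which are not $\Q$-Gorenstein, are not of klt type, and have no polarized endomorphism.

\begin{example}\label{exa-nonpol}
Let $T$ be the projective cone over $E\times\PP^1$ with respect to $\OO_E(1)\boxtimes\OO(1)$. The map $([2],z^4)$ induces a polarized endomorphism of $T$. The vertex is neither $\Q$-Gorenstein nor a rational singularity. Let $S:=\PP_E(\OO\oplus L)$, where $L\in\Pic^0(E)$ is not torsion. Since $[2]^*L\cong L^2$, the surface $S$ has an int-amplified endomorphism over $[2]$. Hence $X:=T\times S$ has an int-amplified endomorphism.

Suppose that $X$ has a polarized endomorphism. The nef cone of $X$ is simplicial, so a power of it descends to a $q$-polarized endomorphism $h$ of $S$. This lies over an endomorphism $g$ of $E$ of degree $q$. The two disjoint sections of $S$ are the only curves in their extremal ray. So, after iteration, $h^*$ multiplies each of them by $q$. Restricting to one section gives $g^*L\cong L^q$. But $g^*-q$ is an isogeny of $\Pic^0(E)$, because $\deg g\neq q^2$. So $L$ is torsion, a contradiction.
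\end{example}

\end{document}
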